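\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex}{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eo}{e_{\mathrm{orb}}}
\numberwithin{equation}{section}

\begin{document}
\title{Alexander Polynomials, Abelian Integrals and\\ Webs on the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a plane curve with arbitrary singularities can carry a ramified rank one local system with large first cohomology only if a fixed proportion of the curve is invariant under a web of order at most six and of small degree. For irreducible curves this gives an absolute bound for the multiplicities of the roots of the Alexander polynomial, except for leaves of such webs. We also bound the cohomology by twelve times its largest local counterpart. As an application, the Alexander polynomial of an irreducible curve with nodes and cusps has degree at most $24$, which answers a question of Libgober.
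\end{abstract}

\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification.} 14H50, 14H30, 14C21, 32S55.\\
Keywords: Alexander polynomial, cyclic multiple plane, web, orbifold Euler number.}

\section*{Introduction}
Around 1930 Zariski discovered that the irregularity of a cyclic multiple plane depends on the position of the cusps of its branch curve \cite{Za}. Libgober \cite{Li1} and Esnault \cite{Es} later placed this phenomenon in the theory of the Alexander polynomial $\Delta_C$ of a plane curve $C$. Its roots record the cohomology of rank one local systems on $\PP^2\setminus C$.

By Libgober's divisibility theorem, $\Delta_C$ divides the product of the local Alexander polynomials of the singular points. In known examples it is far smaller. If $C$ is irreducible of degree $d$ and has only nodes and cusps, then $\Delta_C=(t^2-t+1)^s$, and Libgober asked whether $s$ is bounded \cite[Problem 2.1]{Li2}. Cogolludo-Agust\'in and Libgober \cite{CL} identified $2s$ with the Mordell--Weil rank of an elliptic threefold, deduced $s\le 5d/6-1$, and gave an example with $s=4$. Kloosterman \cite{Kl1} gained almost a factor of two by studying the syzygies of the cusps, but his bound is still linear in $d$. For roots of prime power order there are the modular bounds of Papadima and Suciu \cite{PS} for line arrangements, recently extended to other curves in \cite{CM}.

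We prove two restrictions on $h=\dim H^1(\PP^2\setminus C,L)$. Here $C$ is any reduced curve, and $L$ has rank one, finite order and non-trivial monodromy around every component.

The first restriction does not involve the singularities at all. The known way to make $h$ large is to take for $C$ many members of a pencil, and such a curve is invariant under a foliation of degree about $2d/h$. Theorem \ref{thm:web} shows that a differential equation of this size always exists. If $h\ge 10^4$, then a subcurve of degree at least $d/12$ is invariant under a web of order at most $6$ and degree at most $2000\,d/h$. The reason is that the abelian integrals on the multiple plane, suitably normalized, are multivalued sections of a very negative line bundle, and that their singular parts are multiples of one function. A degree count in the manner of the Pl\"ucker formulas then shows that the span of their $k$-jets grows only linearly in $k$. The web consists of the characteristics of the resulting differential equations.

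The second restriction replaces the product in the divisibility theorem by a least common multiple. By Theorem \ref{thm:local}, $h$ is at most twelve times the largest dimension of the corresponding local cohomology group. This gives $s\le 12$ in Libgober's problem, and a lower bound for the number of cusps of the shape expected in \cite{Kl1}. The proof uses the classes $i\alpha\wedge\bar\alpha$ of holomorphic one-forms, which were studied by Causin and Pirola \cite{CP} and are close to the height pairing of \cite{Kl2}. They satisfy a quartic identity, resembling the anomaly equation exploited by Park and Taylor \cite{PT}. We average this identity as in Welch's bound \cite{We} and compare the result with Langer's form of the Bogomolov--Miyaoka--Yau inequality \cite{La}.

The paper has three sections. In the first we express $h$ through one-forms on a multiple plane. In the second we study jets of their integrals, prove Theorem \ref{thm:web} and specialize it to irreducible curves (Corollary \ref{cor:irr}). The last section contains the local bound and the application to cuspidal curves (Corollary \ref{cor:cusp}). We do not prove an absolute bound for \emph{all} irreducible curves. The case which remains is described in Remark \ref{rem:open}.

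\section{Cyclic Multiple Planes}

In this section we fix notation and collect the standard facts which relate local systems on the plane to holomorphic one-forms.

Let $C\subset\PP^2$ be a reduced complex curve of degree $d$, with equation $f=\prod_{j=1}^r f_j$ and irreducible components $C_j=\{f_j=0\}$ of degree $d_j$. Put $U=\PP^2\setminus C$. We write $h^1$ for the dimension of $H^1$.

\begin{defn}
A rank one local system $L$ on $U$ is called ramified if its monodromy around each $C_j$ is $\exp(2\pi i a_j)$ with $a_j$ rational and $0<a_j<1$. We set
\[
A=A(L)=\sum_j a_jd_j\in\mathbb{Z},\qquad z=\prod_j f_j^{a_j}.
\]
\end{defn}

We regard $z$ as a multivalued section of $\cO(A)$. It defines a cyclic cover of $U$ with group $G$, whose order is the order of $L$. Let $X$ be a smooth projective $G$-equivariant compactification of this cover with a morphism to $\PP^2$. Denote by $V(L)$ the space of holomorphic one-forms on $X$ of the shape $z\beta$, where $\beta$ is a rational one-form on $\PP^2$ with values in $\cO(-A)$. This is the eigenspace in $H^0(X,\Omega^1_X)$ of a faithful character $\chi$ of $G$, and it does not depend on the model $X$. The system $L^{-1}$ gives the same cover, the character $\chi^{-1}$, and $A(L^{-1})=d-A$.

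\begin{lem}\label{lem:forms}
Let $L$ be ramified.
\begin{enumerate}
\item $h^1(U,L)=\dim V(L)+\dim V(L^{-1})$.
\item If $\alpha\in V(L)$ and $\alpha'\in V(L^{-1})$, then $\alpha\wedge\alpha'=0$.
\item Near a smooth point of $C$, each $\alpha\in V(L)$ can be written as $d(z\varphi)$ with $\varphi$ a holomorphic section of $\cO(-A)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X^\circ$ be the preimage of $U$, and let $D_i$ be the components of its complement. Consider the $\chi$-part of the exact sequence
\[
0\to H^1(X)\to H^1(X^\circ)\to\bigoplus_i\CC\,[D_i]\to H^2(X).
\]
A component dominating some $C_j$ is fixed by an inertia group on which $\chi$ is non-trivial, so it does not contribute. The other components are contracted in $\PP^2$, hence their classes are linearly independent. Thus $H^1(X^\circ)_\chi=H^1(X)_\chi$, and the Hodge decomposition gives the first point.

The form $\alpha\wedge\alpha'$ is $G$-invariant. It therefore comes from a holomorphic two-form on a rational surface and vanishes. For the third point, take the local primitive of $\alpha$ on the cover which vanishes at the given point. It is an eigenfunction of the inertia group, hence equal to $f_j^{a_j}$ times a holomorphic function on the plane.
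\end{proof}

Galois conjugate local systems have the same $h^1$. This lets us control $A$.

\begin{lem}\label{lem:conj}
Every ramified $L$ has a Galois conjugate with $d/6\le A\le 5d/6$.
\end{lem}
\begin{proof}
For $n\ge2$, let $n_0$ be the product of the distinct primes dividing $n$. We have $x(1-x)=\frac16-B_2(x)$, where $B_2$ is the Bernoulli polynomial. Its distribution relation and M\"obius inversion show that the mean of $x(1-x)$ over the reduced fractions $x\in(0,1)$ with denominator $n$ is
\[
\frac16-\frac{\mu(n_0)\,n_0}{6n^2},
\]
with $\mu$ the M\"obius function. This is at least $5/36$, since $\mu(n_0)=1$ forces $n\ge6$. Hence some conjugate satisfies $\sum_j (d_j/d)\,a_j(1-a_j)\ge 5/36$. By concavity $(A/d)(1-A/d)\ge5/36$, which is the claim.
\end{proof}

The Alexander polynomial $\Delta_C$ is the characteristic polynomial of the monodromy on $H^1(\{f=1\},\CC)$, see \cite{Ra}. The root $1$ has multiplicity $r-1$. Any other root $\lambda$ satisfies $\lambda^d=1$ and has multiplicity $h^1(U,L_\lambda)$, where $L_\lambda$ has monodromy $\lambda$ around every component.

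For a singular point $p$, let $B_p$ be a Milnor ball and let $\Delta_p$ be the characteristic polynomial of the local monodromy. By the Wang sequence, $h^1(B_p\setminus C,L_\lambda)$ is at most the multiplicity of $\lambda$ in $\Delta_p$. A node has $\Delta_p=t-1$, and an ordinary cusp has $\Delta_p=t^2-t+1$.

\begin{ex}
Let $C$ be the union of $n\ge3$ general members of a general pencil $\langle P,Q\rangle$ of degree $\delta$. For $\lambda^n=1$, $\lambda\ne1$, the system $L_\lambda$ comes from the line with $n$ punctures, and $h^1(U,L_\lambda)\ge n-2$. The local cohomology at a base point has dimension $n-2$.
\end{ex}

\section{Jets of Abelian Integrals and Webs}

In this section we show that large cohomology forces the curve to satisfy a differential equation of small degree. We write $\Omega$ and $T$ for the cotangent and tangent bundles of $\PP^2$, and $\mathbf{k}$ for its function field.

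\begin{defn}
A web of order $e\ge1$ and weight $w$ is a section $\omega$ of $S^e\Omega(w)$ with finitely many zeros. A curve is invariant if $\omega$ pulls back to zero on its smooth part. The web is irreducible if it is irreducible as a binary form over $\mathbf{k}$.
\end{defn}

The usual degree of a web, the number of its tangencies with a general line, is $w-2e\ge0$. By Gauss's lemma a web is a product of irreducible webs, and orders and weights add. A web of order one is a foliation.

\begin{thm}\label{thm:web}
Let $L$ be ramified and suppose that $h=h^1(U,L)\ge10^4$. Then there is a web of order at most $6$ and weight at most $2000\,d/h$ whose invariant components in $C$ have total degree at least $d/12$.
\end{thm}

\begin{cor}\label{cor:irr}
Let $C$ be irreducible, and suppose that a root of $\Delta_C$ has multiplicity $h\ge10^4$. Then $C$ is invariant under an irreducible web of order $e$, with $2\le e\le6$, and weight at most $2000\,d/h$.
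\end{cor}

\begin{ex}[continued]
The union of $n$ members of the pencil is invariant under $P\,dQ-Q\,dP$, which has weight $2\delta=2d/n$.
\end{ex}

By Lemma \ref{lem:conj} we may assume $d/6\le A\le5d/6$. After replacing $L$ by $L^{-1}$ if necessary, we may also assume that $V=V(L)$ has dimension $q\ge h/2$. We keep these assumptions for the rest of the section.

Let $\cP$ be the sheaf of holomorphic sections $\varphi$ of $\cO(-A)$ on $U$ with $d(z\varphi)\in V$. It is a local system of rank $q+1$, and it fits into an exact sequence
\[
0\longrightarrow\CC\, z^{-1}\longrightarrow\cP\longrightarrow V\longrightarrow0
\]
with constant quotient. Let $J^k$ be the bundle of $k$-jets of $\cO(-A)$. The kernel of $J^k\to J^{k-1}$ is $S^k\Omega(-A)$.

The expression $zf^k\,j^k(z^{-1})$ is an algebraic section of $J^k(A+kd)$ without zeros on $U$. At a smooth point of $C$ and for $k\ge1$, its value is a non-zero multiple of $(df)^k$, because $a_j(a_j+1)\cdots(a_j+k-1)\neq0$. It therefore spans a saturated subsheaf
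\[
\ell_k\simeq\cO(-A-kd)\subset J^k.
\]

For $\alpha\in V$ choose local lifts $\varphi\in\cP$. The jets $j^k\varphi$ define a single-valued section of $J^k/\ell_k$ on $U$. By Lemma \ref{lem:forms}(3) it is holomorphic at the smooth points of $C$. It thus extends to a section of the reflexive hull and is algebraic.

Let $R_k\subset J^k$ be the saturated subsheaf containing $\ell_k$ such that $R_k/\ell_k$ is generically generated by these sections. Its fibre at a general point consists of the $k$-jets of $\cP$. We have $R_0=\cO(-A)$, and $R_k\to R_{k-1}$ is generically surjective. For $k\ge1$ denote its kernel by $g_k$ and put
\[
e_k=\operatorname{rank}g_k,\qquad \nu_k=-\deg g_k(A),\qquad \sigma_k=\deg\operatorname{coker}(R_k\to R_{k-1})\ge0.
\]
The sheaf $g_k(A)$ is saturated in $S^k\Omega$, which embeds in a sum of copies of $\cO(-k)$. Hence $\nu_k\ge ke_k$. Jets of high order separate the elements of $\cP$, so $\sum_{k\ge1}e_k=q$.

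\begin{prop}\label{prop:degree}
For every $k\ge1$ we have
\begin{equation}\label{eq:degree}
\sum_{i=1}^k\,(e_iA+\nu_i+\sigma_i)\le kd.
\end{equation}
In particular $e_1+\dots+e_k<6k$.
\end{prop}
\begin{proof}
The left hand side equals $\deg R_0-\deg R_k$. The torsion-free sheaf $R_k/\ell_k$ is generically generated by sections which are regular in codimension one. Its degree is thus non-negative, that is, $\deg R_k\ge-A-kd$. The last assertion follows from $A\ge d/6$ and $\nu_i\ge ie_i$.
\end{proof}

We now identify the $e_k$ with a Hilbert function. Let $S=\bigoplus_k S_k$ be the symmetric algebra of $T$ at the generic point, a polynomial ring in two variables over $\mathbf{k}$. Let $I_k\subset S_k$ be the annihilator of $g_k$.

\begin{lem}\label{lem:hilbert}
\begin{enumerate}
\item $I=\bigoplus_k I_k$ is an ideal.
\item For $k\ge15$ we have $e_{k+1}\le e_k\le6$.
\item If $k\ge15$ and $e_k=e_{k+1}=e>0$, then there is an $F\in S_e$ with $I_k=FS_{k-e}$ and $I_{k+1}=FS_{k+1-e}$.
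\end{enumerate}
\end{lem}
\begin{proof}
Trivialize $\cO(-A)$ on an affine chart. Then $I_k$ consists of the symbols of order $k$ of the differential operators of order at most $k$ over $\mathbf{k}$ which annihilate $\cP$. The annihilator of $\cP$ is a left ideal, which gives the first point.

We use the two-variable case of the theorems of Macaulay and Gotzmann \cite{Go}. A non-zero subspace $W\subset S_k$ satisfies $\dim S_1W\ge\dim W+1$, with equality only if $W=FS_{\dim W-1}$ for some form $F$. Since $e_k=k+1-\dim I_k$, it follows that $e_{k+1}\le e_k$ whenever $I_k\neq0$, and that equality then has the consequence stated in (3).

Suppose $e_k\ge7$. Then $e_i\ge\min(i+1,7)$ for all $i\le k$, so $7k-15<6k$ by Proposition \ref{prop:degree}. Hence $e_k\le6$ for $k\ge15$. In particular $I_k\ne0$ in this range, which completes the proof.
\end{proof}

Through the isomorphism $T\simeq\Omega(3)$, a non-zero $F\in S_e$ defines a web of order $e$. If $w$ is its weight, then $F$ spans a saturated subsheaf $\cO(3e-w)\subset S^eT$. The component $C_j$ is invariant exactly when a local generator of this subsheaf vanishes on $df_j$ along $C_j$.

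\begin{lem}\label{lem:cost}
Let $F\in S_e$ define a web of weight $w$. Let $d'$ be the total degree of the invariant components of $C$, and let $k\ge e$.
\begin{enumerate}
\item If $I_k=FS_{k-e}$, then $\nu_k\ge w(k-e+1)$.
\item If $I_k\supset FS_{k-e}$, then $\sigma_k\ge d-d'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M$ be the cokernel of $F:S^{k-e}T(3e-w)\to S^kT$. It is locally free outside a finite set. As $\deg S^kT=\frac32k(k+1)$, we find
\[
\deg M=w(k-e+1)+\tfrac32e(e-1).
\]
In the first case $g_k(A)=M^\vee$, and the claim follows.

In the second case $g_k(A)\subset M^\vee$. Take a general point of a non-invariant component of $C$. There $g_k$, $R_k$ and $R_{k-1}$ are subbundles. The vector $(df)^k$ lies in the fibre of $\ell_k\subset R_k$ and maps to zero in $J^{k-1}$. It does not lie in the fibre of $g_k$, since $F(df)\neq0$. Hence $R_k\to R_{k-1}$ drops rank along this component.
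\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:web}]
Let $K$ be the largest index with $e_K>0$. Then $e_k\ge1$ for $k\le K$, and Proposition \ref{prop:degree} gives $K>q/6\ge h/12$. Put $l=\lceil h/1000\rceil\ge10$. Since $h\ge10^4$, we have
\begin{equation}\label{eq:K}
K\ge55l+99.
\end{equation}
The sequence $e_{15},\dots,e_K$ is non-increasing with values in $\{1,\dots,6\}$. By \eqref{eq:K} some value occurs at least $l$ times. Let $e$ be the first such value, and let $k_1\ge15$ be the first index in this range at which it occurs. Then $k_1\le15+5(l-1)$. Put $k_2=k_1+l-1$. By Lemma \ref{lem:hilbert} there is an $F\in S_e$ with $I_k\supset FS_{k-e}$ for all $k\ge k_1$, with equality for $k\le k_2$. Let $w$ and $d'$ be as in Lemma \ref{lem:cost}.

Apply \eqref{eq:degree} with $k=k_2$. Lemma \ref{lem:cost}(1) gives
\[
\frac{w\,l\,k_2}{2}\le w\sum_{k=k_1}^{k_2}(k-5)\le k_2(d-A)\le\frac56k_2d.
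\]
Therefore
\begin{equation}\label{eq:w}
w\le\frac{5d}{3l}\le\min\Big(\frac{2000\,d}{h},\frac d6\Big).
\end{equation}
Now apply \eqref{eq:degree} with $k=K$. Lemma \ref{lem:cost}(2) gives
\[
(K-5l-9)(d-d')\le K(d-A)\le\tfrac56Kd.
\]
By \eqref{eq:K} we have $K-5l-9\ge\frac{10}{11}K$. Hence $d-d'\le\frac{11}{12}d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:irr}]
The root is different from $1$, so the construction above applies. As $C$ is irreducible, it is invariant under an irreducible factor $\omega$ of the web. The weight $w$ of $\omega$ satisfies \eqref{eq:w}. We have to exclude that $\omega$ is a foliation.

Suppose it is. Then $df\wedge\omega/f$ is regular. By Lemma \ref{lem:forms}(3), for each $\alpha\in V$ the form $z^{-1}\alpha\wedge\omega$ is a section of $\cO(w-3-A)$. It vanishes because $w\le d/6\le A$. So the forms in $V$ are pairwise proportional over the function field of $X$.

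By the theorem of Castelnuovo and de Franchis, they come from a curve $\Gamma$ under a morphism $X\to\Gamma$ with connected fibres. This morphism is determined by $V$, hence equivariant, and $G$ acts faithfully on $\Gamma$. We obtain a pencil $\PP^2\dashrightarrow\Gamma/G\simeq\PP^1$ with irreducible general member, and our cover is the pull-back of $\Gamma\to\PP^1$. If the latter has $n$ branch points, then $q\le n-2$.

The member of the pencil over a branch point either contains $C$ or is a multiple curve, since the cover is unramified outside $C$. A pencil with irreducible general member has at most two multiple members \cite[\S2.2]{CL}. Thus $n\le3$ and $q\le1$, a contradiction.
\end{proof}

\section{Hermitian Forms and Local Alexander Polynomials}

In this section we bound $h^1(U,L)$ in terms of the singularities. The argument is independent of the previous section.

\begin{thm}\label{thm:local}
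Let $L$ be ramified. Let $\rho$ be the maximum of $h^1(B_p\setminus C,L)$ over the singular points $p$ of $C$, with $\rho=0$ if there are none. Then
\[
h^1(U,L)\le12\rho.
\]
In particular $\Delta_C$ divides $(t-1)^{r-1}\big(\operatorname{lcm}_p\Delta_p\big)^{12}$.
\end{thm}

\begin{cor}\label{cor:cusp}
Suppose that $C$ has only nodes and ordinary cusps. Then
\[
\Delta_C=(t-1)^{r-1}(t^2-t+1)^s\qquad\text{with } s\le12,
\]
and $C$ has at least $\frac{s}{3(s+1)}d^2$ cusps. If moreover $C$ is irreducible and $6\mid d$, then the elliptic curve $u^2+v^3=f(x,y,1)$ has rank at most $24$ over $\CC(x,y)$.
\end{cor}

We use the language of infinitely near points \cite{Ca}. For such a point $y$, let $m_y$ be the multiplicity of the strict transform of $C$, and let $D_y$ be the germ of the reduced total transform. Let $\varepsilon_y$ be the number of exceptional curves through $y$. It is $0$ for points of the plane, $1$ for \emph{free} points and $2$ for \emph{satellite} points. Thus $D_y$ has multiplicity $m_y+\varepsilon_y$.

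Let $Y\to\PP^2$ be the minimal sequence of blow-ups which makes the strict transform $\widetilde C$ smooth and the total transform a normal crossing divisor. Let $\cK_p$ be the set of its centres over $p$, including $p$, and let $\cK=\bigcup_p\cK_p$. Write $H$ for the class of a line and $\cE_y$ for the total transform of the exceptional curve of $y$.

We may assume that there is a morphism $g:X\to Y$. The normalization of $Y$ in $X$ has only cyclic quotient singularities, so all curves contracted by $g$ are rational.

Put $V=V(L)$ and $q=\dim V$. For $\alpha\in V$ the class of $i\alpha\wedge\bar\alpha$ is $G$-invariant and orthogonal to the contracted curves. It is therefore the pull-back of a class
\[
\Theta_\alpha=b_0(\alpha)H-\sum_{y\in\cK}b_y(\alpha)\cE_y\in H^2(Y,\mathbb{R}).
\]
Here $b_0$ is a positive definite Hermitian form on $V$. The form $b_y(\alpha)=\Theta_\alpha\cdot\cE_y$ is positive semi-definite, and its kernel consists of the forms which restrict to zero on every curve of $X$ over $y$. Let $r_y$ be the codimension of this subspace. It does not change when $X$ is blown up, so $r_y$ is defined for every infinitely near point. If $y$ lies over $p$, then $r_y\le r_p$.

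\begin{prop}\label{prop:welch}
If $q>0$, then
\[
d^2\le\Big(1+\frac1q\Big)\sum_{y\in\cK}m_y^2\,\frac{r_y}{r_y+1}.
\]
\end{prop}
\begin{proof}
We have $\Theta_\alpha^2=0$ because $\alpha\wedge\alpha=0$. A curve of $X$ dominating a component of $C$ is fixed pointwise by an element of $G$ which multiplies $\alpha$ by a scalar different from $1$. So $\alpha$ restricts to zero on it, and $\Theta_\alpha\cdot\widetilde C=0$. These two facts read
\begin{equation}\label{eq:quartic}
b_0(\alpha)^2=\sum_yb_y(\alpha)^2,\qquad d\,b_0(\alpha)=\sum_ym_yb_y(\alpha).
\end{equation}
Choose $\alpha$ at random according to the standard complex Gaussian measure of $b_0$. A Hermitian form $b$ has mean $\operatorname{tr}b$ and second moment $(\operatorname{tr}b)^2+\operatorname{tr}(b^2)$. If $b$ has rank $n>0$, then $\operatorname{tr}(b^2)\ge(\operatorname{tr}b)^2/n$. With $t_y=\operatorname{tr}b_y$ we get from \eqref{eq:quartic}
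\[
q(q+1)\ge\sum_{r_y>0}\Big(1+\frac1{r_y}\Big)t_y^2,\qquad qd=\sum_{r_y>0}m_yt_y.
\]
The Cauchy--Schwarz inequality now gives the claim.
\end{proof}

To use this inequality we need bounds for the ranks.

\begin{lem}\label{lem:rank}
Let $p$ be a singular point, and let $y$ be a point at which $D_y$ has multiplicity $n\ge2$.
\begin{enumerate}
\item $r_p\le h^1(B_p\setminus C,L)$ and $r_y\le n-1$.
\item If $D_y$ has at least two tangents, then $r_y\le n-2$. If it has only one, corresponding to the point $y'$ on the blow-up, then $r_y=r_{y'}$.
\item If $m=m_p\ge3$ and $r_p=m-1$, then $C$ has a point of multiplicity $m$ in the first neighbourhood of $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\alpha$ is exact over the complement of a curve in a neighbourhood of $y$. Its primitive extends holomorphically over the whole neighbourhood and is constant on compact curves. So $\alpha$ restricts to zero on the curves over $y$. This proves the bound for $r_p$.

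Let $x$ be a local coordinate at $y$. Let $D'$ be the union of the branches of $D_y$ other than $\{x=0\}$, and put $n'=D'\cdot\{x=0\}\ge1$. We claim that
\begin{equation}\label{eq:disc}
r_y\le n'-1.
\end{equation}
In a suitable bidisc, the complement $W$ of $D'\cup\{x=0\}$ is fibred by $x$ over a punctured disc. The fibre $\Phi$ is a disc with $n'$ punctures. If $L|_\Phi$ is non-trivial, then $H^1(W,L)$ injects into $H^1(\Phi,L)$, which has dimension $n'-1$, and the first paragraph applies. If $L|_\Phi$ is trivial, the cover is locally branched at most along $\{x=0\}$. All curves over $y$ are then rational, and $r_y=0$. This proves \eqref{eq:disc}, and a general choice of $x$ gives $r_y\le n-1$.

For the second point, blow up $y$. The strict transform of $D_y$ meets the new exceptional curve $E$ in points $y_1,\dots,y_k$, with intersection numbers $n_i$ adding up to $n$. By \eqref{eq:disc}, with $x$ an equation of $E$, we have $r_{y_i}\le n_i-1$. Over the other points of $E$ there are only rational curves.

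On the curves dominating $E$, every $\alpha$ restricts to zero if the monodromy around $E$ is non-trivial. Otherwise the restrictions lie in one eigenspace of the holomorphic forms on a cyclic cover of $E$ with at most $k$ branch points. This eigenspace has dimension at most $\max(k-2,0)$. Altogether
\[
r_y\le(n-k)+\max(k-2,0),
\]
and $r_y=r_{y_1}$ if $k=1$.

In the situation of the third point, (2) shows that there is a single tangent $y_1$ and that $r_{y_1}=m-1$. By (1) we have $m_{y_1}\ge m-1$. Suppose that equality holds. Then $D_{y_1}$ has multiplicity $m$. By (2) it has a single tangent $y_2$, which is that of the exceptional curve, and $r_{y_2}=m-1\ge2$. The strict transform of $C$ meets this exceptional curve with multiplicity $m$, so $m_{y_2}\le1$. Hence $D_{y_2}$ has multiplicity at most $3$ and at least two tangents. This gives $r_{y_2}\le1$, a contradiction.
\end{proof}

The opposite estimate comes from the following results of Langer.

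\begin{thm}[\cite{La}]\label{thm:langer}
Let $(Z,B)$ be a log canonical normal projective surface with a rational boundary, and suppose that a multiple of $K_Z+B$ is effective. Then
\[
(K_Z+B)^2\le3\,\eo(Z,B).
\]
Here $\eo(Z,B)$ is the weighted Euler characteristic in which a singular point $x$ of $Z$ or of the support of $B$ has a local weight $\eo(x)$. Any other point has weight $1-a$ if it lies on a component with coefficient $a$, and weight $1$ otherwise. The local weights have the following properties.
\begin{enumerate}
\item At a smooth point of $Z$ we have $\eo(x)\le(1-\frac12\operatorname{mult}_xB)^2\le1$.
\item Under log crepant pull-back by a finite map of germs, branched only at $x$ and along components with coefficient one, $\eo(x)$ is multiplied by the degree.
\item If $Z$ is smooth at $x$ and $B$ is $\frac13$ times a curve with an $A_k$-singularity, then $\eo(x)$ equals $\frac38,\frac{25}{72},\frac{121}{360}$ for $k=2,3,4$, and $\frac13$ for $k\ge5$.
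\end{enumerate}
\end{thm}

The inequality is Theorem 0.1 of \cite{La}, and (1) is (0.2.3). For (2) see Theorem 1.6, Definition 3.1 and Corollary 3.7, and for (3) see Theorem 9.4.2 and \S11.2.

By taking cyclic covers of arbitrarily large degree, we deduce from (1) and (2) that $\eo(x)\le0$ whenever $x$ is a smooth point of $Z$ on a smooth component with coefficient one. The same then holds for the quotient of such a germ by $\pm1$.

We construct a pair $(Z,B)$ as follows. For a free point $y$ on $C$, let $i_y$ be the local intersection number of the strict transform of $C$ with the exceptional curve. Call $y$ \emph{mild} if $m_y\le2$ and $i_y\le3$.

We leave the double points of $C$ untouched. If $m_p\ge3$, we blow up the set $\cB_p$ of those $y\in\cK_p$ for which neither $y$ nor any predecessor is mild. Call $p$ \emph{repeated} if $m_p\ge3$ and $C$ has a point of multiplicity $m_p$ in the first neighbourhood of $p$. In this case the exceptional curve of $p$ has become a $(-2)$-curve which misses the strict transform of $C$ and meets one other exceptional curve. We contract it.

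Let $Z$ be the resulting surface. Let $B$ be the sum of the exceptional curves, of three general lines, and of $\frac13$ times the strict transform of $C$.

For a double point $p$ of type $A_k$ put
\[
\gamma(p)=\tfrac98\big(k+2-3\eo(p)\big).
\]
For $m_p\ge3$ put $\gamma(p)=\sum_{y\in\cK_p}\gamma_y$, increased by $\frac9{16}$ if $p$ is repeated. Here, with $n=m_y$,
\[
\gamma_y=\begin{cases}
n^2-\frac34n-\frac98&\text{if }y=p,\\[2pt]
n^2-\frac38n-\frac98&\text{if }y\in\cB_p\text{ is free},\\[2pt]
\frac98n(n-1)&\text{if }y\notin\cB_p\text{ is free},\\[2pt]
n^2&\text{if }y\in\cB_p\text{ is a satellite},\\[2pt]
\frac98n^2&\text{if }y\notin\cB_p\text{ is a satellite}.
\end{cases}
\]

\begin{prop}\label{prop:bmy}
We have $\sum_p\gamma(p)\le d^2$.
\end{prop}
\begin{proof}
On $Z$ the strict transform of $C$ meets the exceptional curves only at mild points. There the pair is log canonical by inversion of adjunction, since $i_y/3\le1$. At a double point $B$ has multiplicity $2/3$. At a singular point of $Z$ the pair is the quotient of a plane with a line by $\pm1$. So $(Z,B)$ is log canonical. The three lines form an anticanonical divisor of $\PP^2$, hence a multiple of $K_Z+B$ is effective.

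The blow-up of $y$ adds $(2-\varepsilon_y-m_y/3)\cE_y$ to the log canonical divisor. A contracted $(-2)$-curve has degree $-1$ with respect to this divisor, so its contraction increases the square by $\frac12$. Thus
\[
(K_Z+B)^2=\frac{d^2}9-\sum_pv_p.
\]
Here $v_p=0$ for double points, and otherwise $v_p=\sum_{y\in\cB_p}(2-\varepsilon_y-m_y/3)^2$, diminished by $\frac12$ if $p$ is repeated.

Let $\mu_p$ be the Milnor number. The complement of the three lines is a torus, and its intersection with $C$ has Euler characteristic $-d^2+\sum\mu_p$. Points on components with coefficient one contribute at most zero to $\eo(Z,B)$. Writing $\eo(p)=0$ for $m_p\ge3$, we obtain
\[
3\eo(Z,B)\le d^2-\sum_p\big(\mu_p+2-3\eo(p)\big).
\]
Theorem \ref{thm:langer} therefore gives
\[
\sum_p\tfrac98\big(\mu_p+2-3\eo(p)-v_p\big)\le d^2.
\]
It remains to identify the summands. The multiplicities at the satellite points over $p$ add up to $m_p$ minus the number of branches. Together with the formulas of Milnor and Noether this yields
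\[
\mu_p+2=\sum_{y\in\cK_p}m_y(m_y-1)+\sum_{y\in\cK_p\text{ satellite}}m_y-m_p+3.
\]
Collecting the terms which belong to each $y$, we get $\gamma(p)$.
\end{proof}

To compare the two propositions, consider the increasing function
\[
\phi(n)=\frac n{n+1}\Big(1+\frac1{12n+1}\Big).
\]
It satisfies $\phi(0)=0$, $\phi(1)=\frac7{13}$, $\phi(2)=\frac{52}{75}$ and $\phi(n)\le1-\frac{11}{12(n+1)}$.

\begin{lem}\label{lem:compare}
For every singular point $p$ we have $\sum_{y\in\cK_p}m_y^2\phi(r_y)<\gamma(p)$.
\end{lem}
\begin{proof}
For a node we have $r_p=0$ and $\eo(p)\le\frac49$, so the claim holds. For an $A_k$-point with $k\ge2$ we have $r_y\le1$, $\sum m_y^2=2(k+1)$ and $\eo(p)\le\frac38$. The claim then follows from
\[
\tfrac{14}{13}(k+1)<\tfrac98\big(k+\tfrac78\big),
\]
which holds for $k=2$ and hence for all larger $k$.

Now let $m=m_p\ge3$, and put $s_y=\gamma_y-m_y^2\phi(r_y)$. We divide $\cK_p$ into groups on which the sum of the $s_y$ is non-negative. Throughout, $n=m_y$ and the bounds for $r_y$ come from Lemma \ref{lem:rank}.

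\emph{Satellite points.} Here $r_y\le n$. So $s_y\ge n^2(1-\phi(n))\ge\frac6{13}n$. If $y\notin\cB_p$, then even $s_y\ge(\frac6{13}+\frac18)n=\frac{61}{104}n$.

\emph{Free points with $i_y=n$.} The germ $D_y$ has at least two tangents, so $r_y\le n-1$. If $n\le2$, then $y$ is mild. We get $s_y=0$ for $n=1$ and $s_y\ge\frac94-\frac{28}{13}>0$ for $n=2$. If $n\ge3$, then $y\in\cB_p$ and
\begin{equation}\label{eq:free}
s_y\ge\tfrac{13}{24}n-\tfrac98>0.
\end{equation}

\emph{Free points with $i_y>n$.} Here $r_y\le n$. Let $E$ be the exceptional curve through $y$. We group $y$ with the points of $C$ following $y$ on the strict transforms of $E$. These are satellites, and their multiplicities add up to $i_y-n$. A satellite belongs to at most one such group, because $E$ must be the older of the two exceptional curves through it.

If $y\notin\cB_p$, then $n\le2$ and these satellites are not in $\cB_p$ either. If $y\in\cB_p$ and $n\le2$, then $i_y\ge4$. We obtain the following lower bounds.
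\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c}
&s_y&\text{sum over the satellites}\\\hline
y\notin\cB_p,\ n=1&-\frac7{13}&\frac{61}{104}\\
y\notin\cB_p,\ n=2&-\frac{157}{300}&\frac{61}{104}\\
y\in\cB_p,\ n=1&-\frac{27}{26}&\frac{18}{13}\\
y\in\cB_p,\ n=2&-\frac{389}{600}&\frac{12}{13}\\
y\in\cB_p,\ n\ge3&\frac5{16}n-\frac98\ge-\frac3{16}&\frac6{13}
\end{array}
\]
In each row the total is positive.

\emph{The point $p$.} If $r_p\le m-2$, then $s_p\ge\frac m6-\frac5{24}>0$, and we are done. Otherwise $r_p=m-1$ and $s_p\ge\frac m6-\frac98$. By Lemma \ref{lem:rank}(3), $p$ is then repeated. Its first infinitely near point $y$ is free with $i_y=m_y=m$, so \eqref{eq:free} gives
\[
s_p+s_y+\tfrac9{16}\ge\tfrac{17}{24}m-\tfrac{27}{16}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We first show $q\le12\rho$. Otherwise $q\ge12r_y+1$ for all $y$, by Lemma \ref{lem:rank}(1). Proposition \ref{prop:welch} shows that $C$ is singular. Combined with Lemma \ref{lem:compare} and Proposition \ref{prop:bmy}, it gives the contradiction
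\[
d^2\le\sum_{y\in\cK}m_y^2\phi(r_y)<\sum_p\gamma(p)\le d^2.
\]
By complex conjugation $L^{-1}$ has the same $\rho$. In view of Lemma \ref{lem:forms}(1), the theorem follows if one of $V(L)$ and $V(L^{-1})$ is zero.

Suppose that neither is zero, and take non-zero forms $\alpha\in V(L)$ and $\alpha'\in V(L^{-1})$. Lemma \ref{lem:forms}(2) gives $\Theta_\alpha\cdot\Theta_{\alpha'}=0$, that is,
\[
b_0(\alpha)b_0(\alpha')=\sum_yb_y(\alpha)b_y(\alpha').
\]
By \eqref{eq:quartic} this is a case of equality in the Cauchy--Schwarz inequality. Hence $\Theta_\alpha$ and $\Theta_{\alpha'}$ are positive multiples of each other. Fix $\alpha'$ and a point $y$ with $b_y(\alpha')>0$. Then $b_y$ is definite on $V(L)$, so $\dim V(L)\le\rho$. By symmetry $h^1(U,L)\le2\rho$.

The statement on $\Delta_C$ is the case $L=L_\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cusp}]
The shape of $\Delta_C$ and the bound $s\le12$ follow from Theorem \ref{thm:local}. For irreducible $C$ with $6\mid d$, the rank of the elliptic curve is $\deg\Delta_C$ by \cite[Theorem 1.1]{CL}.

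Suppose $s>0$, and let $L=L_\lambda$ with $\lambda$ a primitive sixth root of unity. Nodes have $r_p=0$. Over a cusp, the forms can restrict non-trivially only to the curves dominating the last exceptional curve. These cover a line with three branch points, so the $\chi$-part of their first cohomology has dimension at most one. It cannot contain both a holomorphic and an antiholomorphic class. The proportionality of $\Theta_\alpha$ and $\Theta_{\alpha'}$ found above therefore shows that $V(L)$ or $V(L^{-1})$ is zero, and we may assume $q=s$.

A cusp has multiplicities $2,1,1$ and $r_y\le1$. If there are $c$ cusps, Proposition \ref{prop:welch} gives $d^2\le3c(1+1/s)$.
\end{proof}

For sextics with $s=1,2,3$ the corollary requires $6$, $8$ and $9$ cusps. These numbers are sharp \cite{Kl1}.

\begin{rem}\label{rem:open}
The largest exponent $s$ for curves with nodes and cusps lies between $4$ and $12$, and we have not determined it. The unions of members of a pencil show that the linear dependence on $\rho$ in Theorem \ref{thm:local} cannot be improved. For irreducible curves with arbitrary singularities, we do not know whether the multiplicities of the roots of $\Delta_C$ are bounded by an absolute constant. By Corollary \ref{cor:irr}, a sequence of counterexamples would consist of invariant curves of irreducible webs of order between $2$ and $6$, with the ratio of the degree of the curve to the weight of the web tending to infinity.
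\end{rem}

\end{document}
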